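\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}

\title{Maximum independent sets in random subsets\\ and vertex Folkman numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $n$-vertex graphs with independence number $\delta n$, for an absolute constant $\delta>0$, in which a uniformly random set of vertices contains a maximum independent set with probability at least $1-2^{-n/(\log n)^{O(1)}}$. This disproves a conjecture of Friedgut, Kalai and Kindler. It also shows that $n/(\log n)^{O(1)}$ vertices may be needed to meet all maximum independent sets of such a graph, improving Alon's bound of order $\sqrt n$ for a problem of Bollob\'as, Erd\H{o}s and Tuza.

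Finally, by placing related graphs on the lines of a generalised quadrangle, we show that for a fixed number of colours the vertex Folkman number of $K_k$ is at most $k(\log k)^{O(1)}$. This is sharp up to the polylogarithmic factor, and improves the almost quadratic bounds of Dudek and R\"odl and of H\`an, R\"odl and Szab\'o.
\end{abstract}

\section{Introduction}

A natural question about a graph $G$ is how its independence number $\alpha(G)$ responds to the removal of vertices. In a complete graph almost every vertex can be removed without effect. When $\alpha(G)$ is linear in the number of vertices, one expects the opposite behaviour, and two conjectures make this precise. The first was raised by Bollob\'as, Erd\H{o}s and Tuza in the early 1990s \cite{Erdos}. Let $h(G)$ be the smallest size of a set of vertices meeting all maximum independent sets of $G$.

\begin{conj}\label{conj:BET}
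For fixed $\delta>0$, every $n$-vertex graph $G$ with $\alpha(G)\geq\delta n$ has $h(G)=o(n)$.
\end{conj}

The second is due to Friedgut, Kalai and Kindler, who were led to it by Levine's hat problem, see \cite{Alon,AFKK}.

\begin{conj}\label{conj:FKK}
For every $\delta\in(0,1/2)$ there is a $\tau>0$ such that the following holds. If $G$ has $n$ vertices, $\alpha(G)=\delta n$, and $W$ is a uniformly random subset of $V(G)$, then $\mathbb{E}\,\alpha(G[W])\leq(\delta-\tau)n$.
\end{conj}

Conjecture~\ref{conj:FKK} is known for $\delta>1/4$, and for regular graphs when $\delta>1/8$ \cite{AFKK}. Towards Conjecture~\ref{conj:BET}, Alon \cite{Alon} proved that $h(G)=O(\sqrt{n\log n})$ for regular graphs when $\delta>1/4$. He also gave graphs with $\alpha(G)>n/4$ and $h(G)>\sqrt n/2$, and we know of no earlier examples beyond the order $\sqrt n$.

A related problem comes from Ramsey theory. The \emph{vertex Folkman number} $F(r,k)$ is the least order of a $K_{k+1}$-free graph in which every $r$-colouring of the vertices produces a monochromatic $K_k$. Folkman \cite{Folkman} proved that it is finite, and clearly $F(r,k)>r(k-1)$. For fixed $r$, Dudek and R\"odl \cite{DR1} showed that $F(r,k)=O(k^2\log^4k)$. The best bound known to us is $O(k^2\log^2k)$, by H\`an, R\"odl and Szab\'o \cite{HRS}.

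In this paper we disprove Conjecture~\ref{conj:FKK} and show that $F(r,k)=k^{1+o(1)}$. Our construction has a parallel in the \emph{container method} of Kleitman and Winston \cite{KW}, as used by Mattheus and Van de Voorde \cite{MV} to count independent sets in finite geometries and to study them in random subsets. There, every independent set has a small \emph{fingerprint}, which determines a \emph{container} in which the set lies. Expansion keeps fingerprints and containers small, and a random subset can then be analysed one container at a time. When the containers are few and barely larger than $\alpha(G)$, a random half of the vertices retains only about half of the independence number. Containers also underlie Alon's upper bound.

The graphs we build can be described in similar terms, with prescribed fingerprints and containers. Each container induces a disjoint union of slightly trimmed copies of a smaller graph. Its fingerprint selects some copies to be left out and makes up exactly for their loss. An expansion argument shows that any sparse family of copies can be left out, in particular those which the random subset has damaged.

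\paragraph{Organisation of the paper and main results}
In Section~\ref{sec:graphs} we obtain \textbf{graphs with prescribed containers} from certain labelled networks, and in Section~\ref{sec:networks} we construct these networks from expanders. In Section~\ref{sec:amplify} we deduce an \textbf{amplification theorem}, which gives the following for an absolute constant $C$:
\begin{itemize}
\item graphs with $\alpha(G)=\delta n$ in which a random subset contains a maximum independent set with probability at least $1-2^{-n/(\log n)^C}$ (Theorem~\ref{thm:random});
\item a disproof of Conjecture~\ref{conj:FKK}, by graphs with $h(G)\geq n/(\log n)^C$ (Corollary~\ref{cor:conjectures});
\item the bound $F(r,k)\leq k(\log k)^C$ for fixed $r$ and all large $k$ (Corollary~\ref{cor:folkman}).
\end{itemize}
We do not decide Conjecture~\ref{conj:BET}. Our examples show that if it holds, then the saving over $n$ is at most polylogarithmic.

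\section{Graphs with prescribed containers}\label{sec:graphs}

\textbf{Notation.} Logarithms are binary, $[R]=\{1,\dots,R\}$, and $v(G)$ and $\chi(G)$ are the order and the chromatic number of $G$. A \emph{$p$-random} set contains each vertex independently with probability $p$. We write $\varphi(G,p)$ for the probability that a $p$-random subset of $V(G)$ contains no independent set of size $\alpha(G)$. Note that $\varphi(G,p)$ is non-increasing in $p$. A \emph{literal} is a Boolean variable or its negation.

\begin{defin}
An \emph{$(N,R)$-network} is an acyclic directed multigraph whose nodes are $N$ \emph{cells}, some \emph{sources} of in-degree zero, and one \emph{sink} of out-degree zero. Every arc is incident with a cell, and is labelled either by a literal or by a \emph{block}. A block is a set of cells together with an element of $[R]$, called its \emph{class}.

A \emph{route} is a directed path from a source to the sink. It \emph{covers} a cell $x$ if, for every $c\in[R]$, it carries a block of class $c$ containing $x$. A \emph{system} is a set of routes which share no node other than the sink, and whose literals can all be made true simultaneously.
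\end{defin}

We need two properties of networks. The first will bound the independence number, and the second will supply the containers.

\begin{defin}
A network is \emph{sound} if, in every system, one can choose for each route a cell that it covers, in such a way that the chosen cells are distinct.

An \emph{$\eps$-repair} of a set $D$ of cells consists of a set of cells $X\supseteq D$ and a system of $|X|$ routes, none of which visits $X$, with the following property. For every cell $y\notin X$, the blocks on these routes which contain $y$ belong to at most $\eps R$ classes.
\end{defin}

Fix an $(N,R)$-network, a graph $H$, and a partition $V(H)=V_1\cup\dots\cup V_R$, possibly with empty parts. We define a graph $G$ in the spirit of the conflict graphs of \cite{FGLSS}. The \emph{states} are the arcs of the network, together with one \emph{idle} state for each cell. An arc is \emph{owned} by its tail, and an idle state by its cell. A cell is an \emph{end} of a state if it is its owner or its head. Two distinct states \emph{conflict} if
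\begin{enumerate}
\item[(a)] they have the same owner, or
\item[(b)] they are arcs entering the same cell, or
\item[(c)] one is an arc entering a cell and the other is the idle state of that cell, or
\item[(d)] they are arcs labelled by opposite literals.
\end{enumerate}
For every state $s$ take a copy $H_s$ of $H$, with vertices $(s,v)$. If $s$ is labelled by a block of class $c$, delete the part $V_c$ from $H_s$. The graph $G$ is the disjoint union of the graphs $H_s$ with the following edges added.
\begin{itemize}
\item If $s$ and $s'$ conflict, join all of $H_s$ to all of $H_{s'}$.
\item If an arc $e$ is labelled by a block of class $c$ which contains an end of a state $s\neq e$, join all of $H_e$ to all vertices $(s,v)$ of $H_s$ with $v\in V_c$.
\end{itemize}

\begin{lemma}\label{lem:alpha}
If the network is sound, then $\alpha(G)=N\alpha(H)$.
\end{lemma}
\begin{proof}
There are no edges between the copies belonging to idle states, so $\alpha(G)\geq N\alpha(H)$. Conversely, let $I$ be independent and let $U$ be the set of states $s$ for which $I$ meets $H_s$. It suffices to show that $|U|\leq N$. No two states of $U$ conflict, so every node owns at most one of them. Call a cell \emph{empty} if it owns none, and suppose that $u$ states of $U$ are owned by sources. We have to find $u$ empty cells.

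From each of these $u$ sources, follow arcs of $U$ for as long as possible. By (b), the resulting paths share no cell. By (c), a path which stops at a cell stops at an empty cell. By (d), the paths which reach the sink form a system, so we can choose distinct cells covered by them.

Let $x$ be such a covered cell, and let $s$ be a state with end $x$. For every $c\in[R]$ there is an arc $e\in U$ labelled by a block of class $c$ containing $x$. Hence $I$ has no vertex $(s,v)$ with $v\in V_c$: if $s=e$ these vertices were deleted, and otherwise they are joined to all of $H_e$. Thus $s\notin U$. It follows that $x$ is empty and that no path stops at $x$. The $u$ paths therefore give $u$ distinct empty cells.
\end{proof}

In the next lemma, the system of routes plays the part of the fingerprint, and the set $T$ is its container.

\begin{lemma}\label{lem:container}
Suppose that $D$ has an $\eps$-repair. Then there are a set $U$ of $N$ states, none with an end in $D$, and sets $Q_s\subseteq[R]$ of size at most $2\eps R+1$ for $s\in U$, such that
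\[T=\Big\{(s,v): s\in U,\ v\notin\bigcup_{c\in Q_s}V_c\Big\}\]
is a subset of $V(G)$ which spans no edge between different copies $H_s$.
\end{lemma}
\begin{proof}
Let $X$ be the set of cells in the repair. Let $U$ consist of the arcs of the routes and the idle states of those cells which lie neither in $X$ nor on a route. No two of these states conflict, and none has an end in $X$. Each cell outside $X$ owns exactly one of them and the sources own $|X|$ more, so $|U|=N$.

Let $Q_s$ consist of the classes of the blocks on the routes which contain an end of $s$, together with the class of the label of $s$ if this label is a block. Since $s$ has at most two ends, $|Q_s|\leq2\eps R+1$. The claim about $T$ now follows from the definition of $G$.
\end{proof}

\section{Networks from expanders}\label{sec:networks}

From now on $N$ is sufficiently large, and
\[L=\lceil\log N\rceil,\qquad \eps=1/\log L.\]
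The aim of this section is the following statement.

\begin{prop}\label{prop:network}
There is an absolute constant $b$ such that, for all sufficiently large $N$, there is a sound $(N,R)$-network with $L^2\leq R\leq L^3$ in which
\begin{enumerate}
\item there are at most $N/L$ arcs,
\item every node other than the sink has in-degree and out-degree at most $L^3$,
\item every set of at most $N/L^{b+2}$ cells has an $\eps$-repair.
\end{enumerate}
\end{prop}

We use the explicit lossless expanders of Capalbo, Reingold, Vadhan and Wigderson, which we state in terms of sets and circuits.

\begin{theorem}[{\cite[Theorem 7.3]{CRVW}}]\label{thm:CRVW}
There is an absolute constant $C_0$ such that the following holds. Let $L>t\geq2$ be integers, let $0<\eta\leq1/2$, and put $\Delta=2^{C_0\log^3(t/\eta)}$. Then there are maps $g_1,\dots,g_{R_0}:\{0,1\}^L\to\{0,1\}^{L-t}$, with $1\leq R_0\leq\Delta$, each computed by a Boolean circuit of size at most $(L/\eta)^{C_0}$, such that
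\[|g_1(X)\cup\dots\cup g_{R_0}(X)|\geq(1-\eta)R_0|X|\qquad\text{whenever }|X|\leq2^{L-t}/\Delta.\]
\end{theorem}

We apply this with $\eta=\eps/8$ and $t=\lceil b\log L\rceil$, where $b$ will be fixed below, and we put $m=L-t$. Thus $N/(2L^b)\leq2^m\leq2N/L^b$. For large $N$ we have $\Delta\leq L$, and the circuits have size at most $L^{2C_0}$. Repeating every map $L^2$ times gives maps $g_1,\dots,g_R$, with $L^2\leq R\leq L^3$, such that
\begin{equation}\label{eq:expansion}
\sum_{c=1}^R\big(|X|-|g_c(X)|\big)\leq\eta R|X|\qquad\text{whenever }|X|\leq2^m/L.
\end{equation}

We identify binary strings with integers. The cells will be $0,\dots,N-1$, and the integers $0,\dots,2^m-1$ are called \emph{positions}. An \emph{interval} always means a dyadic interval of positions, that is, a set $\{i2^j,\dots,(i+1)2^j-1\}$. Its \emph{parent} is the interval of twice its length containing it. The digits of a position are numbered $1,\dots,m$, starting from the least significant one.

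\subsection{The construction}

Informally, a route carries the name of a cell $x$ through $R$ stages. In stage $c$ it travels to a position near $g_c(x)$, where it picks up a block of class $c$ containing $x$.

A \emph{register} is a string of Boolean variables, read as an integer. Suppose that a condition on some registers is computed by a circuit of size $S$. Introducing a new variable for every gate, as in \cite{Tseitin}, gives $O(S)$ clauses of at most three literals each. These clauses can be satisfied by a choice of the new variables exactly when the condition holds. A \emph{link} from one node to another \emph{testing} this condition is a chain through new nodes, with one step for each clause. A step consists of parallel arcs labelled by the literals of the clause. Every link has its own gate variables.

Take a source for each position, a sink, and a node $(c,i,z,k)$, called a \emph{station}, for all $c\in[R]$, $0\leq i\leq2m$, positions $z$ and $k\in[L]$. Every station has its own $L$-bit register. Every interval $J$ of length at least two has an $(L+1)$-bit register $\sigma_J$. We add the following links, for all values of the indices involved.
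\begin{enumerate}
\item A link from the source $z$ to $(1,0,z,k)$. It tests that the value $x$ in the register of this station satisfies $x<N$. It also tests, for every interval $J\ni z$ of length at least two, that $x<\sigma_J$ if $z$ is in the lower half of $J$, and that $x\geq\sigma_J$ otherwise.
\item For $1\leq i\leq 2m$, a link from $(c,i-1,z,k)$ to $(c,i,z',k')$ whenever $z$ and $z'$ differ at most in digit $\min\{i,2m+1-i\}$. It tests that the registers of the two stations are equal.
\item For every interval $J\ni z$, a link from $(c,2m,z,k)$ to $(c+1,0,z,k')$, or to the sink if $c=R$. It tests that the value $x$ in the register of the first station satisfies $g_c(x)\in J$ and, if $c<R$, that the registers of the two stations are equal. This link has one further step, a single arc labelled by the block $\{y<N:g_c(y)\in J\}$ of class $c$.
\end{enumerate}

At most $L^2$ links enter or leave any source or station in either direction, which gives the degree bound in Proposition~\ref{prop:network}. The number of arcs is at most $2^mL^{C_1}$, where $C_1$ depends only on $C_0$. We fix $b=C_1+2$, so that there are at most $N/L$ arcs. We can therefore identify the stations and the inner nodes of the links with distinct cells, in an arbitrary way. The remaining cells are isolated nodes.

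\begin{lemma}\label{lem:sound}
This network is sound.
\end{lemma}
\begin{proof}
Given a system, fix an assignment which makes all its literals true. The condition tested by every link on a route then holds. So all stations on a route hold the same value $x<N$, and the links of the third kind show that the route covers $x$. Consider two routes with sources $z<z'$ and values $x,x'$. If $J$ is the smallest interval containing $z$ and $z'$, then $x<\sigma_J\leq x'$. Hence the values are distinct.
\end{proof}

\subsection{Finding repairs}

We give the station $(c,i,z,k)$ the \emph{site} $(c,z)$. The inner nodes of a link get the site of the station where it starts, or where it ends in the case of links of the first kind. Every cell on a route thus shares its site with a station on that route.

Let $X$ be a set of at most $2^m/(50L)$ cells. For $c\in[R]$ we define the following sets of positions.
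\begin{itemize}
\item $B_c$ is the set of $z$ such that some cell of $X$ has site $(c,z)$.
\item $Y_c$ is the union of all intervals $J$ with $|J\cap B_c|>|J|/(6m)$.
\item $Z_c=Y_c\cup Y_{c+1}$, where $Y_{R+1}=\emptyset$. We also put $Z_0=Y_1$.
\end{itemize}
The maximal intervals in the definition of $Y_c$ are disjoint, so $|Y_c|\leq6m|B_c|$. Since $\sum_c|B_c|\leq|X|$, we find
\begin{equation}\label{eq:Z}
|Z_c|\leq6m|X|\leq2^m/8\quad(0\leq c\leq R),\qquad\sum_{c=1}^R|Z_c|\leq12m|X|.
\end{equation}
Call an interval $J$ \emph{$c$-overloaded} if more than $2|J\setminus Z_c|$ cells $x\in X$ have $g_c(x)\in J$. By \eqref{eq:Z}, the interval of all positions is not $c$-overloaded. Let $E_c(X)$ be the union of the parents of the $c$-overloaded intervals. Note that $E_c(X)$ can only grow when $X$ grows.

\begin{lemma}\label{lem:overload}
We have $\sum_{c=1}^R|E_c(X)|\leq3\eta R|X|$.
\end{lemma}
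\begin{proof}
Let $J$ be $c$-overloaded and put $X_J=\{x\in X:g_c(x)\in J\}$. Since $|g_c(X_J)|\leq|J|$ and $|X_J|>2|J|-2|J\cap Z_c|$, we have
\[|J|<|X_J|-|g_c(X_J)|+2|J\cap Z_c|.\]
The maximal $c$-overloaded intervals are disjoint, and their parents cover $E_c(X)$. Hence
\[|E_c(X)|\leq2\big(|X|-|g_c(X)|\big)+4|Z_c|.\]
By \eqref{eq:expansion} and \eqref{eq:Z}, the sum over $c$ is at most $(2\eta R+48m)|X|$. Finally, $48m\leq\eta R$ for large $N$, as $R\geq L^2$.
\end{proof}

As in the container algorithm, we now grow the fingerprint one element at a time, and use expansion to show that the process stops early. Expanders are used in a similar way to store sets in \cite{BMRV}.

\begin{lemma}\label{lem:closure}
Let $D$ be a set of at most $2^m/(100L)$ cells. Then there is a set $X\supseteq D$ of at most $2|D|$ cells such that every cell $y\notin X$ satisfies $g_c(y)\in g_c(X)\cup E_c(X)$ for at most $\eps R$ values of $c$.
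\end{lemma}
\begin{proof}
We may assume that $D\neq\emptyset$. Start with $X_0=D$. As long as some cell $y_i$ violates the conclusion for $X_{i-1}$, put $X_i=X_{i-1}\cup\{y_i\}$. Suppose that this continues for $|D|$ steps, and let $X=X_{|D|}$. There are then more than $\eps R|D|$ pairs $(i,c)$ with
\[g_c(y_i)\in g_c(X_{i-1})\cup E_c(X).\]
By \eqref{eq:expansion}, at most $\eta R|X|$ of them have $g_c(y_i)\in g_c(X_{i-1})$. For fixed $c$, the other pairs give distinct elements $g_c(y_i)$ of $E_c(X)$, so by Lemma~\ref{lem:overload} there are at most $3\eta R|X|$ other pairs in total. This is a contradiction, since $4\eta R|X|=\eps R|D|$.
\end{proof}

It remains to find the routes. We send them through random intermediate positions, following Valiant and Brebner \cite{VB}.

\begin{proof}[Proof of Proposition~\ref{prop:network}]
Only the third property is left to prove. Let $|D|\leq N/L^{b+2}\leq2^m/(100L)$, and take $X$ from Lemma~\ref{lem:closure}.

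\medskip
\textbf{Choosing the blocks.} Fix $c\in[R]$ and go through all intervals in order of increasing length. When treating $J$, assign as many as possible of the unassigned $x\in X$ with $g_c(x)\in J$ to positions in $J\setminus Z_c$, subject to each position receiving at most two cells in total. If such an $x$ remains unassigned, then every position of $J\setminus Z_c$ has received two cells whose images lie in $J$, so $J$ is $c$-overloaded.

Hence every $x\in X$ is eventually assigned to a position $\pi_c(x)\notin Z_c$, say while treating the interval $J_c(x)$. This interval contains $g_c(x)$ and $\pi_c(x)$. It is either $\{g_c(x)\}$ or the parent of a $c$-overloaded interval, so
\begin{equation}\label{eq:used}
J_c(x)\subseteq g_c(X)\cup E_c(X).
\end{equation}
By \eqref{eq:Z}, we can also choose an increasing injection $\pi_0$ from $X$ to the positions outside $Z_0$.

\medskip
\textbf{Choosing the stations.} Let $x\in X$ and $c\in[R]$, and choose a position $w$ uniformly at random. Starting from $z_0=\pi_{c-1}(x)$, replace the digits $1,\dots,m$ in turn by those of $w$. Then replace the digits $m,\dots,1$ in turn by those of $\pi_c(x)$. This gives a walk $z_0,\dots,z_{2m}$. For $0\leq i\leq m$, the position $z_i$ is uniform on the interval of length $2^i$ containing $\pi_{c-1}(x)$, and $z_{2m-i}$ is uniform on the interval of length $2^i$ containing $\pi_c(x)$. Neither $\pi_{c-1}(x)$ nor $\pi_c(x)$ lies in $Y_c$, so the walk meets $B_c$ with probability at most $(2m+1)/(6m)\leq1/2$.

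Choose the walks independently for all $x$ and $c$, each conditioned on avoiding the corresponding set $B_c$. The conditioning at most doubles any probability for a single walk, and the maps $\pi_c$ are at most two-to-one. So for fixed $(c,i,z)$, the expected number of $x$ whose walk in stage $c$ has $z_i=z$ is at most $4$. The probability that there are at least $L$ such $x$ is then at most $4^L/L!$. There are at most $N\leq2^L$ triples $(c,i,z)$, and $8^L/L!<1$. We can thus fix the walks so that each triple is used at most $L$ times. Using the last coordinate $k$, we place the walks of different cells $x$ on different stations.

\medskip
\textbf{Choosing the arcs.} For $x\in X$, start at the source $\pi_0(x)$ and follow the links between the stations of $x$, leaving stage $c$ by the link belonging to $J_c(x)$. Put the value $x$ in the registers of these stations. Let $\sigma_J$ be the least $x\in X$ for which $\pi_0(x)$ is at least the first position of the upper half of $J$, and let $\sigma_J=N$ if there is no such $x$. Since $\pi_0$ is increasing, the conditions tested by all the chosen links hold. We can therefore set their gate variables so that every clause has a true literal, and select the corresponding arcs.

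We obtain a system of $|X|$ routes. They do not visit $X$, because the walks in stage $c$ avoid $B_c$. By \eqref{eq:used} and Lemma~\ref{lem:closure}, the blocks on these routes which contain a given cell $y\notin X$ belong to at most $\eps R$ classes. So we have found an $\eps$-repair of $D$.
\end{proof}

\section{The amplification theorem}\label{sec:amplify}

Combining the two previous sections, we can make $\varphi$ much smaller while hardly changing $p$ or the ratio between the independence number and the order.

\begin{theorem}\label{thm:amplify}
There are absolute constants $a$ and $N_0$ such that the following holds for all integers $N\geq N_0$, with $L=\lceil\log N\rceil$ and $\eps=1/\log L$. Let $0<p<1$ and let $H$ be a graph with $\varphi(H,(1-3\eps)p)\leq2^{-L^4}$. Then there is a graph $G$ such that
\begin{enumerate}
\item $\alpha(G)=N\alpha(H)$ and $v(G)\leq(1+1/L)N\,v(H)$,
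\item $\chi(G)\leq L^7\chi(H)$,
\item $\varphi(G,p)\leq2^{-N/L^a}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the network of Proposition~\ref{prop:network}, and put $a=b+3$. We first choose the partition $V_1,\dots,V_R$ of $V(H)$. Call a set $W\subseteq V(H)$ \emph{bad} if there is a $Q\subseteq[R]$ with $|Q|\leq3\eps R$ such that $W\setminus\bigcup_{c\in Q}V_c$ contains no independent set of size $\alpha(H)$.

Suppose that $W$ is $p$-random and that every vertex chooses its part uniformly and independently. For fixed $Q$, the set $W\setminus\bigcup_{c\in Q}V_c$ is then $p'$-random with $p'\geq(1-3\eps)p$. So $W$ is bad with probability at most $2^R2^{-L^4}\leq N^{-2}$. Fix a partition for which a $p$-random set is bad with probability at most $N^{-2}$, and let $G$ be the graph of Section~\ref{sec:graphs}.

There are at most $N+N/L$ states, so the first property follows from Lemma~\ref{lem:alpha}.

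The conflicts of types (a), (b) and (c) form a graph of maximum degree at most $2L^3+1$ on the states, which we colour properly with $3L^3$ colours. For a vertex $(s,v)$ of $G$, record the colour of $s$, whether $s$ is labelled by a negated variable, the part containing $v$, and the colour of $v$ in an optimal colouring of $H$. This distinguishes the endpoints of every edge inside a copy and of every edge arising from a conflict. An edge arising from a block of class $c$ on an arc $e$ has one endpoint in the part $V_c$. Its other endpoint lies in $H_e$, from which $V_c$ was deleted. So this is a proper colouring, and $\chi(G)\leq6L^3R\chi(H)\leq L^7\chi(H)$.

Finally, choose independent $p$-random sets $W_s\subseteq V(H)$ for all states $s$. The vertices $(s,v)$ of $G$ with $v\in W_s$ form a $p$-random set $W\subseteq V(G)$. With $u=\lceil N/L^a\rceil$, the probability that at least $u$ of the sets $W_s$ are bad is at most $(2N)^uN^{-2u}\leq2^{-u}$.

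Suppose that fewer than $u$ are bad, and let $D$ be the set of ends of the corresponding states. Then $|D|\leq2N/L^a\leq N/L^{b+2}$, so $D$ has an $\eps$-repair. Let $U$ and $T$ be given by Lemma~\ref{lem:container}. Every state has an end, so no $W_s$ with $s\in U$ is bad. Since $2\eps R+1\leq3\eps R$, the set $W\cap T$ contains an independent set of size $\alpha(H)$ in each of the $N$ copies $H_s$ with $s\in U$. Their union is a maximum independent set of $G$.
\end{proof}

\subsection{First application: maximum independent sets in random subsets}

A complete graph has a very small value of $\varphi$, and can serve as the first $H$. The losses in Theorem~\ref{thm:amplify} are small enough for us to iterate it indefinitely.

\begin{theorem}\label{thm:random}
There is an absolute constant $C$ such that the following holds. For every $p\in(0,1)$ there is a $\delta\in(0,1/2)$ such that, for infinitely many $n$, some $n$-vertex graph $G$ satisfies
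\[\alpha(G)=\delta n\qquad\text{and}\qquad\varphi(G,p)\leq2^{-n/(\log n)^C}.\]
\end{theorem}
\begin{proof}
Let $L_1$ be a large integer, and define
\[N_j=2^{L_j},\qquad L_{j+1}=\lfloor N_j^{1/5}\rfloor,\qquad\eps_j=1/\log L_j.\]
If $L_1$ is large enough, then for all $j$ we have $N_j\geq N_0$, $N_{j+1}\geq N_j^2$ and $L_{j+1}^4\leq N_j/L_j^a$, and moreover
\[\prod_{j\geq1}(1-3\eps_j)\geq\frac12,\qquad\prod_{j\geq1}(1+1/L_j)\leq2.\]
Put $p_0=p/2$ and $p_j=p_{j-1}/(1-3\eps_j)$, so that $p_j\leq p$ for all $j$.

Let $G_0=K_w$ with $w=\lceil2L_1^4/p\rceil$. Then $\varphi(G_0,p_0)=(1-p/2)^w\leq2^{-L_1^4}$. Given $G_{j-1}$ with $\varphi(G_{j-1},p_{j-1})\leq2^{-L_j^4}$, Theorem~\ref{thm:amplify} applied with $N_j$ and $p_j$ gives a graph $G_j$ with
\[\varphi(G_j,p_j)\leq2^{-N_j/L_j^a}\leq2^{-L_{j+1}^4},\]
so the process continues. By induction, $\alpha(G_j)=N_1\cdots N_j$ and $v(G_j)\leq2w\,\alpha(G_j)$.

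Add vertices joined to all other vertices until there are exactly $n=2w\,\alpha(G_j)$ vertices. This does not change the maximum independent sets, and the resulting graph $G$ has $\alpha(G)=\delta n$ with $\delta=1/(2w)$. For large $j$ we have
\[n\leq2wN_{j-1}^2N_j\leq2w(L_j+1)^{10}N_j\leq L_j^{11}N_j.\]
As $L_j\leq\log n$, we conclude that $\varphi(G,p)\leq2^{-n/(\log n)^{a+11}}$.
\end{proof}

\begin{cor}\label{cor:conjectures}
There are absolute constants $\delta\in(0,1/2)$ and $C$, and $n$-vertex graphs $G$ with $\alpha(G)=\delta n$ for infinitely many $n$, such that
\[\mathbb{E}\,\alpha(G[W])=\delta n-o(1)\qquad\text{and}\qquad h(G)\geq n/(\log n)^C,\]
where $W$ is a uniformly random subset of $V(G)$. In particular, Conjecture~\ref{conj:FKK} is false.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:random} with $p=1/2$. Then $0\leq\alpha(G)-\mathbb{E}\,\alpha(G[W])\leq n\,\varphi(G,1/2)=o(1)$. If $W$ avoids a set meeting all maximum independent sets, then it contains none of them. Hence $2^{-h(G)}\leq\varphi(G,1/2)$.
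\end{proof}

\begin{remark}
We have not tried to optimise $\delta$ or $C$. Some restriction on $\delta$ is necessary, since Conjecture~\ref{conj:FKK} holds for $\delta>1/4$. Our examples are not the graphs arising in Levine's hat problem, and they do not decide that problem.
\end{remark}

\subsection{Second application: vertex Folkman numbers}

To pass from random subsets to all dense subsets, we place random copies of the complement of our graph on the lines of a generalised quadrangle. Random constructions on these geometries were used by Dudek and R\"odl \cite{DR2}. Here $\varphi$ is so small that a quadrangle of polylogarithmic order suffices.

Recall that for every prime power $q$ there is a generalised quadrangle with $\nu=(q+1)(q^2+1)$ points and $\nu$ lines \cite{PT}. Each line has $q+1$ points and each point is on $q+1$ lines. Two points lie on at most one line, and any set of pairwise collinear points is contained in a line.

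\begin{theorem}\label{thm:density}
There is an absolute constant $C$ such that the following holds for every $\gamma\in(0,1]$ and all sufficiently large $k$. There is a $K_{k+1}$-free graph $\Gamma$ on at most $k(\log k)^C$ vertices in which every set of at least $\gamma\,v(\Gamma)$ vertices contains a $K_k$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:amplify} with $N=k$, $p=\gamma^2/64$ and $H=K_{L^5}$. Its hypothesis holds for large $k$, as $(1-p/2)^{L^5}\leq2^{-L^4}$. We obtain a graph $G$ on $M\leq2kL^5$ vertices with $\alpha(G)=k$ and $\varphi(G,p)\leq2^{-k/L^a}$. Fix a proper colouring of $G$ with colours $1,\dots,\chi$, where $\chi=L^{12}$.

Let $q$ be a power of two with $L^{a+18}\leq q\leq2L^{a+18}$, and take a generalised quadrangle as above. Put $s=\lceil128\chi M/(\gamma^2q)\rceil$. For large $k$ we have
\begin{equation}\label{eq:s}
s<\frac{\gamma k}{8L^a}.
\end{equation}

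\textbf{Colouring the lines.} On every line, colour the points uniformly at random with $\chi$ colours, making independent choices for all incident point-line pairs. Call a line \emph{balanced} if every colour appears on it between $(q+1)/(2\chi)$ and $2(q+1)/\chi$ times. For a set $P$ of points, call a line $\ell$ \emph{$P$-good} if it is balanced and every colour appears at least $\gamma(q+1)/(8\chi)$ times on $P\cap\ell$.

If $|P|\geq\gamma\nu/2$, then by averaging at least $\gamma\nu/4$ lines contain at least $\gamma(q+1)/4$ points of $P$. By Chernoff's bound, each of these lines fails to be $P$-good with probability at most $\theta=3\chi\exp(-\gamma q/(32\chi))=o(1)$, independently of the others. The probability that more than $\gamma\nu/8$ of them fail is thus at most $2^\nu\theta^{\gamma\nu/8}<2^{-\nu}$. We can therefore fix the colourings so that there are at least $\gamma\nu/8$ $P$-good lines for every $P$ with $|P|\geq\gamma\nu/2$.

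\medskip
\textbf{Defining the graph.} Replace every point $x$ by a clique $S_x$ on $s$ vertices. These cliques partition $V(\Gamma)$, so $v(\Gamma)=\nu s\leq k(\log k)^C$ for an absolute constant $C$. For a balanced line $\ell$, let $A_{\ell,i}$ be the union of the sets $S_x$ over the points $x$ of colour $i$ on $\ell$. Then $|A_{\ell,i}|\geq64M/\gamma^2$. Choose an injection $f_\ell:V(G)\to V(\Gamma)$ by mapping the $i$-th colour class of $G$ into $A_{\ell,i}$ by a uniformly random injection, independently for all $\ell$ and $i$. Join $f_\ell(u)$ and $f_\ell(v)$ whenever $u$ and $v$ are distinct and non-adjacent in $G$.

We claim that $\Gamma$ is $K_{k+1}$-free. A clique inside one set $S_x$ has at most $s\leq k$ vertices. If a clique meets several sets $S_x$, then the corresponding points are pairwise collinear, and hence lie on one line $\ell$. All its edges between different sets $S_x$ come from $f_\ell$, so the clique lies in the image of $f_\ell$. Two of its vertices in different sets $S_x$ have non-adjacent preimages by definition. Two of its vertices in the same set $S_x$ have preimages of the same colour. So the preimage of the clique is independent in $G$, which proves the claim.

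\medskip
\textbf{Dense subsets.} Fix $X\subseteq V(\Gamma)$ with $|X|\geq\gamma\nu s$. The set $P$ of points $x$ with $|X\cap S_x|\geq\gamma s/2$ has size at least $\gamma\nu/2$. If $\ell$ is $P$-good, then $|X\cap A_{\ell,i}|\geq\gamma^2|A_{\ell,i}|/32$ for every $i$. Reveal $f_\ell$ one vertex at a time. Whatever the earlier choices, a vertex of colour $i$ is mapped into $X$ with probability at least
\[\frac{|X\cap A_{\ell,i}|-M}{|A_{\ell,i}|}\geq\frac{\gamma^2}{64}=p.\]
Hence $f_\ell^{-1}(X)$ can be coupled so as to contain a $p$-random subset of $V(G)$. An independent set of size $k$ in $f_\ell^{-1}(X)$ gives a $K_k$ in $X$. By the independence of the lines and \eqref{eq:s}, the probability that $X$ contains no $K_k$ is at most
\[\varphi(G,p)^{\gamma\nu/8}\leq2^{-\gamma\nu k/(8L^a)}<2^{-\nu s}.\]
A union bound over the at most $2^{\nu s}$ sets $X$ completes the proof.
\end{proof}

\begin{cor}\label{cor:folkman}
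There is an absolute constant $C$ such that $F(r,k)\leq k(\log k)^C$ for every $r$ and all $k$ sufficiently large in terms of $r$. In particular, $F(r,k)=k^{1+o(1)}$ for fixed $r$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:density} with $\gamma=1/r$, and consider a largest colour class. The last statement follows since $F(r,k)\geq k$.
\end{proof}

\end{document}
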